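\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,enumerate}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\pD}{{}^{\mathrm{p}}\!D}
\newcommand{\fram}{\mathfrak{m}}
\newcommand{\fran}{\mathfrak{n}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hA}{\widehat{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
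\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{Connectivity for singularities of small multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the link of a normal complex singularity of dimension $n$ and multiplicity $e$ is $(n-e)$-connected, and that Lazarsfeld's Barth-type theorem for branched coverings of projective space holds for all normal coverings, in every characteristic. Both bounds are sharp. They come from a purity theorem for constructible sheaves on regular schemes, proved with big Cohen--Macaulay algebras, which also bounds the cohomological dimension of an ideal in terms of multiplicity.
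\end{abstract}

\maketitle

A smooth complex projective variety that covers $\P^n$ with small degree $d$ is topologically close to $\P^n$: Lazarsfeld showed in 1980 that the two have the same cohomology in degrees $\leq n+1-d$ \cite{Laz80}, and the same is true of homotopy groups \cite{FL,Laz84}. The proofs embed the covering in a vector bundle of rank $d-1$, whose ampleness comes from Kodaira vanishing. For the fundamental group, on the other hand, neither smoothness nor characteristic $0$ is needed, as every normal covering of degree $\leq n$ is simply connected \cite{GL,FL}. To our knowledge, it has remained open whether the full theorem holds in that generality, where the bundle no longer exists and Kodaira vanishing fails. By passing to cones, one sees this as the graded case of a local problem: how much of the topology of an arbitrary normal singularity is forced by its multiplicity? We solve both problems in this paper.

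\subsection*{Statement of results}
Varieties are reduced, and are defined over algebraically closed fields. Our only assumption on singularities is Serre's condition $S_2$, which holds for normal schemes and for Cohen--Macaulay ones. The main result is local.

\begin{theorem}
\label{thm:link}
Let $X$ be an $S_2$ complex variety, and let $x \in X$ be a point at which $X$ has dimension $n$ and multiplicity $e \geq 2$. Then the link of $X$ at $x$ is $(n-e)$-connected.
\end{theorem}

The singularity need not be isolated. The bound is attained by a normal singularity for every $n > e \geq 2$, and no bound exists without $S_2$ (\S\ref{ss:examples}). An \'etale version holds in all characteristics, and also in mixed characteristic if multiplicity is replaced by degree over a regular subring (Corollary \ref{cor:etale}). As consequences, we obtain a Lefschetz hyperplane theorem for arbitrary normal varieties and a criterion for parafactoriality (Corollaries \ref{cor:lefschetz} and \ref{cor:parafactorial}).

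For $e=2$ the singularity is a hypersurface, and Theorem \ref{thm:link} is due to Milnor \cite{Mil}; Hamm extended Milnor's theorem to complete intersections \cite{Ham}. There are also bounds in terms of the embedding codimension \cite{Ogu,Lyu93}. That codimension is at most $e-1$ for Cohen--Macaulay singularities, but not for normal ones. The nearest algebraic statement we know is Huneke's: a complete local ring containing a field which has multiplicity $e$ and satisfies $S_e$ is Cohen--Macaulay \cite{Hun}.

Applying the local results to cones extends Lazarsfeld's theorem with no loss in the range.

\begin{theorem}
\label{thm:barth}
Let $X$ be a connected $S_2$ projective variety over an algebraically closed field $k$, and let $f:X \to \P^n$ be a finite surjective map of degree $d \geq 2$.
\begin{enumerate}
\item For every integer $N \geq 1$, the map $H^i(\P^n,\Z/N) \to H^i(X,\Z/N)$ on \'etale cohomology is bijective for $i \leq n+1-d$, and injective for $i = n+2-d$.
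\item If $k = \C$, then $\pi_i(X) \to \pi_i(\P^n)$ is bijective for $i \leq n+1-d$, and surjective for $i = n+2-d$.
\end{enumerate}
\end{theorem}

Here $N$ may be divisible by the characteristic. For singular $X$, Peternell and Sommese had extended the positivity of Lazarsfeld's bundle to normal Cohen--Macaulay complex coverings with finitely many non-rational singular points \cite[Theorem 1.3]{PSo}. Our third result is the coherent counterpart of Theorem \ref{thm:link}.

\begin{theorem}
\label{thm:cd}
Let $Q$ be a regular local ring containing a field, and let $I \subset Q$ be an ideal such that $Q/I$ is $S_2$ of multiplicity $e \geq 2$. Then $H^i_I(Q) = 0$ for $i > \hgt(I) + e - 2$.
\end{theorem}

This too is sharp. It should be compared with the bounds in terms of height \cite{Fal,HL}, which grow with $\dim(Q)$, and those in terms of depth \cite{PSz,DT,Ma}.

\subsection*{An outline of the proof}
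A singularity of multiplicity $e$ is, locally, a covering $f:X \to Y$ of degree $e$ of a smooth variety. We stratify $Y$ by the number of points in the fibre, and show that {\em every stratum is affine over $Y$} (Theorem \ref{thm:affine}). Each passage from one stratum to the next then costs at most one unit of depth, whether \'etale or coherent, and the sheaf $f_*\F_\ell/\F_\ell$ lives on at most $e-1$ strata. This accounts for the bounds.

Affineness is deduced from a connectedness statement. If $Y$ is strictly local, $X$ is connected, and $U$ is a connected $Y$-scheme whose affine hull has a point over the closed point of $Y$, then $U \times_Y X$ is connected. This would be easy if $f$ were flat. We therefore replace $\calO_X$ by a big Cohen--Macaulay algebra \cite{HH,And}, which is flat over $Y$, prove the statement there, and descend. The technique of passing to a large Cohen--Macaulay extension to prove a Lefschetz-type statement appears in work of Bhatt and de Jong \cite{BdJ}.

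Theorem \ref{thm:affine} has two precursors. Gaffney and Lazarsfeld bounded the codimension of higher ramification loci of coverings of varieties \cite{GL,LazT}. The \'etale locus of a map from a normal scheme to an excellent regular one is affine over the source; see \cite[Tag 0ECD]{Stacks} in equal characteristic, and Zelich's recent proof \cite{Zel}, via absolute integral closures, in mixed characteristic.

\section{Singularities of small multiplicity}

This section contains the proofs of Theorems \ref{thm:link} and \ref{thm:cd}. The connectedness statement is established in \S\ref{ss:connected}, and is used in \S\ref{ss:strata} to show that strata are affine. We draw the consequences for \'etale cohomology in \S\ref{ss:etale}, for links in \S\ref{ss:links}, and for coherent cohomology in \S\ref{ss:cd}. The examples in \S\ref{ss:examples} show that the results are optimal.

\subsection{Connectedness over a regular local ring}
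\label{ss:connected}

We work in the following setting.

\begin{notation}
\label{not:local}
Let $(R,\fram,k)$ be an excellent strictly henselian regular local ring of dimension $n$, and set $Y = \Spec(R)$. Given a finite Galois extension of the fraction field of $R$ with group $G$, let $A$ be the integral closure of $R$ in it, and let $g:Z = \Spec(A) \to Y$ be the projection. Then $A$ is a normal local domain, finite over $R$. By excellence, its completion $\hA = A \otimes_R \hR$ is a domain.
\end{notation}

The deep input is the following theorem of Hochster--Huneke \cite{HH} and, in mixed characteristic, Andr\'e \cite{And}.

\begin{theorem}
\label{thm:bigcm}
Every complete noetherian local domain $(D,\fran)$ admits an algebra $B_0$ such that $\fran B_0 \neq B_0$ and every system of parameters of $D$ is a regular sequence on $B_0$.
\end{theorem}

We first put such an algebra in a convenient form.

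\begin{lemma}
\label{lem:B}
There is an $\hA$-algebra $B$ with the following properties:
\begin{enumerate}
\item $B$ is flat over $\hR$, and $B/\fram B$ is a local ring.
\item For any $\hR$-module $M$ and any $0 \neq \xi \in M \otimes_{\hR} B$, there is an $\hR$-linear map $\lambda:B \to \hR$ with $(1 \otimes \lambda)(\xi) \neq 0$.
\item $\Spec(B) \to \Spec(\hA)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $B_0$ as in Theorem \ref{thm:bigcm} for $D = \hA$. Let $B_1$ be its localisation at a prime containing $\fram B_0$, and let $B$ be the $\fram$-adic completion of $B_1$. Then $B/\fram B = B_1/\fram B_1$ is local. A regular system of parameters of $R$ is a regular sequence on $B_1$, so $\mathrm{gr}_\fram(B_1) = (B_1/\fram B_1) \otimes_k \mathrm{gr}_\fram(R)$. Lifting a $k$-basis of $B_1/\fram B_1$ therefore identifies $B$ with the completion of a non-zero free module $\hR^{\oplus J}$.

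By Artin--Rees, the functor sending a finite $\hR$-module $M$ to the completion of $M^{\oplus J}$ is exact. It agrees with $M \otimes_{\hR} B$ for finite free $M$, and hence for all finite $M$. Thus $B$ is flat, and the coordinate maps embed $M \otimes_{\hR} B$ in $\prod_J M$. This proves (1), and (2) for finite $M$. The general case of (2) follows as $\xi$ comes from a finite submodule of $M$.

For (3), choose an $\hR$-linear $\lambda \neq 0$. The map $B \to \Hom_{\hR}(\hA,\hR)$ sending $b$ to $a \mapsto \lambda(ab)$ is $\hA$-linear and non-zero. Its image is a non-zero finite torsion free module over the domain $\hA$, so it has a non-zero fibre at every prime. The same is then true of $B$.
\end{proof}

Property (2) makes idempotents behave as though $B$ were finite and flat.

\begin{lemma}
\label{lem:idempotent}
Let $(T,\fran,\kappa)$ be a local $\hR$-algebra. An idempotent $\epsilon \in T \otimes_{\hR} B$ that vanishes in $\kappa \otimes_{\hR} B$ is zero.
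\end{lemma}
\begin{proof}
Write $T$ as a filtered union of noetherian local $\hR$-subalgebras dominated by $T$. Then $\epsilon$ is defined over one of them, say with residue field $\kappa_0$. Since $\kappa_0 \otimes B \to \kappa \otimes B$ is injective, we may assume $T$ is noetherian. Now $\epsilon = \epsilon^j \in \fran^j (T \otimes B)$ for all $j$. Hence $(1 \otimes \lambda)(\epsilon) \in \bigcap_j \fran^j = 0$ for every $\lambda$, and Lemma \ref{lem:B} (2) applies.
\end{proof}

The promised connectedness statement follows.

\begin{proposition}
\label{prop:connected}
Let $U$ be a connected noetherian $R$-scheme with $\fram \Gamma(U,\calO_U) \neq \Gamma(U,\calO_U)$. Then $U \times_Y Z$ is connected.
\end{proposition}
\begin{proof}
Set $U' = U \otimes_R \hR$ and $S = \Gamma(U',\calO_{U'}) = \Gamma(U,\calO_U) \otimes_R \hR$. By hypothesis, there is a prime $\fran \subset S$ containing $\fram S$. Let $\epsilon$ be an idempotent function on $U \times_Y Z$. As $B$ is flat over $\hR$, it pulls back to an idempotent
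\[ \epsilon_B \in \Gamma(U' \otimes_{\hR} B,\calO) = S \otimes_{\hR} B. \]
The ring $\kappa(\fran) \otimes_{\hR} B = \kappa(\fran) \otimes_k B/\fram B$ has connected spectrum, since $B/\fram B$ is local and $k$ is separably closed. After possibly replacing $\epsilon$ with $1-\epsilon$, we may assume that $\epsilon_B$ vanishes in this ring. By Lemma \ref{lem:idempotent}, it then vanishes in $S_\fran \otimes_{\hR} B$.

Choose a minimal prime of $S$ inside $\fran$. The ring $S$ embeds in the product of the coordinate rings of a finite affine cover of $U'$, so this prime is the image of some point $u' \in U'$. Thus $\epsilon$ vanishes on $\Spec(\kappa(u') \otimes_{\hR} B)$. By Lemma \ref{lem:B} (3), this scheme surjects onto the fibre of $U \times_Y Z \to U$ over the image $u \in U$ of $u'$. Hence the open and closed subset $E = \{\epsilon = 1\}$ misses that fibre.

The group $G$ acts transitively on the fibres of the finite surjection $U \times_Y Z \to U$. So the images of $G \cdot E$ and of its complement partition $U$ into two closed sets, and the second contains $u$. As $U$ is connected, $E$ is empty.
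\end{proof}

\subsection{Affineness of strata}
\label{ss:strata}

Fix a prime $\ell$, and set $\Lambda = \F_\ell$. Sheaves are \'etale sheaves of $\Lambda$-vector spaces. For a point $y$ of a scheme, $H^i_y(-)$ denotes cohomology of the strict localisation at $y$ with supports in its closed point. In this subsection, $Y$ is any excellent regular integral scheme, with generic point $\eta$.

\begin{definition}
A constructible sheaf $\calF$ on $Y$ is {\em reflexive} if $H^i_y(\calF) = 0$ for all $y \in Y$ and $i < \min(2,\dim \calO_{Y,y})$. A {\em covering} of $Y$ is a finite surjective map $f:X \to Y$ such that $X$ is $S_2$ and each irreducible component of $X$ dominates $Y$. Its {\em number of sheets} is the number of points in the geometric generic fibre.
\end{definition}

Both notions are stable under strict localisation of $Y$.

\begin{example}
\label{ex:reflexive}
If $f:X \to Y$ is a covering, then $f_*\Lambda$ is reflexive. Indeed, $\dim \calO_{X,x} = \dim \calO_{Y,f(x)}$ by going down, and a local ring of depth $\geq 2$ has connected punctured spectrum \cite{Har}. The rank of $f_*\Lambda$ at $y$ is the number of points in the geometric fibre over $y$.

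If $j:U \to Y$ is a dense open immersion, then $H^i_y(j_*\calG) = 0$ for $i \leq 1$, $y \notin U$, and any $\calG$. So $j_*\calG$ is reflexive whenever $\calG$ is, for instance when $\calG$ is a local system.
\end{example}

\begin{notation}
For $\calF$ reflexive, let $Y_{\leq s}$ and $Y_s$ be the sets of points where the stalk of $\calF$ has rank $\leq s$ and exactly $s$ respectively. For a covering $f$, this notation refers to $f_*\Lambda$. Locally closed subsets carry the reduced structure.
\end{notation}

\begin{lemma}
\label{lem:specialise}
The specialisation maps of a reflexive sheaf $\calF$ are injective. In particular, $Y_{\leq s}$ is closed, and $\calF$ is locally constant on $Y_s$.
\end{lemma}
\begin{proof}
Take a non-zero section of $\calF$ over a strict localisation of $Y$, and a generic point $z$ of its support. Then $H^0_z(\calF) \neq 0$, so $z$ has codimension $0$. The strict localisation is irreducible, so the section vanishes nowhere. It follows that the rank, a constructible function, cannot increase under specialisation. On $Y_s$ all specialisation maps are bijective, which means that $\calF|_{Y_s}$ is locally constant.
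\end{proof}

Proposition \ref{prop:connected} translates into a Hartogs property for reflexive sheaves.

\begin{proposition}
\label{prop:hartogs}
Let $Y = \Spec(R)$ be as in Notation \ref{not:local}, and let $U$ be as in Proposition \ref{prop:connected}. For any reflexive $\calF$, the map $H^0(Y,\calF) \to H^0(U,\calF|_U)$ is bijective.
\end{proposition}
\begin{proof}
Injectivity follows from Lemma \ref{lem:specialise}. Choose $g:Z \to Y$ as in Notation \ref{not:local} so that the Galois action on the geometric generic stalk $V$ of $\calF$ factors through $G$. Set $\calG = \eta_*\eta^*\calF$. Then $\calF \subset \calG$ by Lemma \ref{lem:specialise}, and $\calG = (g_*V)^G$ because $Z$ is normal.

By base change for the finite map $g$, a section $a \in H^0(U,\calF|_U)$ gives a $G$-equivariant locally constant function $U \times_Y Z \to V$. This function is constant by Proposition \ref{prop:connected}. So $a$ is the pullback of some $v \in V^G = H^0(Y,\calG)$.

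Let $D \subset Y$ be the support of the image of $v$ in $\calG/\calF$. It is closed, and it misses both $\eta$ and the image of $U$. If $y$ is a generic point of $D$, then $0 \neq H^0_y(\calG/\calF) \subset H^1_y(\calF)$, since $H^0_y(\calG) = 0$. Thus $y$ has codimension $1$. As $R$ is factorial, $D$ is the zero locus of some $h \in R$. Now $h$ is invertible on $U$, so $h \notin \fram$ by the hypothesis on $U$. Hence $D$ is empty, and $v$ is a section of $\calF$.
\end{proof}

All of our results rest on the following purity theorem.

\begin{theorem}
\label{thm:affine}
Let $\calF$ be a reflexive sheaf on an excellent regular integral scheme $Y$. Then $Y_s \to Y$ is an affine morphism for every $s$.
\end{theorem}
\begin{proof}
We may assume $Y$ is affine. Then $U = Y_s$ is open in the affine scheme $Y_{\leq s}$. Set $S = \Gamma(U,\calO_U)$. The map $\Spec(S) \to Y_{\leq s}$ is an isomorphism over $U$, so it is enough to show that no point of $\Spec(S)$ lies over a point $y \in Y_{\leq s-1}$.

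Suppose one does. Let $(R,\fram)$ be the strict henselisation of $\calO_{Y,y}$, which is excellent, and set $U_R = U \times_Y \Spec(R)$. By flat base change, $\fram$ does not generate the unit ideal of $\Gamma(U_R,\calO)$. Let $W \to U_R$ be the $\mathrm{GL}_s(\Lambda)$-torsor of bases of $\calF|_{U_R}$. Then $\Gamma(U_R,\calO)$ is the ring of invariants of a finite group acting on $\Gamma(W,\calO)$, so the latter ring is an integral extension of the former. By lying over, $\fram \Gamma(W,\calO) \neq \Gamma(W,\calO)$. The same then holds for some connected component $W_0$ of $W$. Proposition \ref{prop:hartogs} gives
\[ s = \dim H^0(W_0,\calF|_{W_0}) = \dim H^0(\Spec(R),\calF) \leq s-1, \]
which is absurd.
\end{proof}

In particular, the codimension bound of Gaffney and Lazarsfeld has a version over any excellent regular base.

\begin{corollary}
\label{cor:codim}
If $\calF$ has generic rank $r$ and $s \leq r$, then each irreducible component of $Y_{\leq s}$ has codimension $\leq r-s$.
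\end{corollary}
\begin{proof}
Let $s < r$, and let $y$ be a generic point of $Y_{\leq s}$. The punctured spectrum of the local ring of $Y_{\leq s+1}$ at $y$ is affine by Theorem \ref{thm:affine}, so this ring has dimension $\leq 1$. As $Y$ is catenary, we conclude by descending induction on $s$.
\end{proof}

\subsection{\'Etale depth}
\label{ss:etale}

Let $Y = \Spec(R)$ be as in Notation \ref{not:local}, and assume $\ell$ is invertible in $R$. Let $U$ be locally closed in a finite $Y$-scheme. For $K \in D^b_c(U,\Lambda)$, we write $K \in \pD^{\geq c}$ if
\[ H^i_u(K) = 0 \quad \text{for all } u \in U \text{ and } i < c - \delta(u), \]
where $\delta(u)$ is the dimension of the closure of the image of $u$ in $Y$. On a variety we use the same notation with $\delta(u) = \dim \overline{\{u\}}$. The condition can be checked \'etale locally, and after finite pushforward. We need two facts about it.

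\begin{theorem}[Gabber]
\label{thm:gabber}
One has $\Lambda_Y \in \pD^{\geq n}$. If $j$ is an affine immersion into $Y$, then $j_!$ preserves $\pD^{\geq c}$.
\end{theorem}

The first assertion follows from absolute purity \cite[Expos\'e XVI]{ILO}. The second is dual, by \cite[Expos\'e XVII]{ILO}, to the affine Lefschetz theorem \cite[Expos\'e XV]{ILO}, which says that $\R^q j_*$ lowers the maximum of $\delta$ on the support of a constructible sheaf by at least $q$. For varieties it is \cite[Corollaire 4.1.3]{BBD}.

We obtain an analogue for constructible sheaves of the syzygy theorem \cite{EG}: small rank forces large depth.

\begin{theorem}
\label{thm:depth}
Let $\calF$ be a reflexive sheaf on $Y$, of rank $r$ at the generic point and $r_0$ at the closed point. Then $\calF \in \pD^{\geq c}$ for $c = n - \max(r-r_0-1,0)$.
\end{theorem}
\begin{proof}
Let $j_s:Y_s \to Y$ be the inclusion. We claim that $\Lambda_{Y_{\leq s}} \in \pD^{\geq n-r+s}$ for $s \leq r$. The case $s = r$ is part of Theorem \ref{thm:gabber}. If the claim holds for $s$, then $\Lambda_{Y_s} \in \pD^{\geq n-r+s}$ as $Y_s$ is open in $Y_{\leq s}$. By Theorems \ref{thm:affine} and \ref{thm:gabber}, the same is true of $j_{s!}\Lambda$. The exact sequence
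\[ 0 \to j_{s!}\Lambda \to \Lambda_{Y_{\leq s}} \to \Lambda_{Y_{\leq s-1}} \to 0 \]
then gives the claim for $s-1$.

Since $j_s^*\calF$ is locally constant, the same reasoning shows that $j_{s!}j_s^*\calF \in \pD^{\geq n-r+s}$, and likewise for any local system on $Y_s$. Let $\calF_0 \subset \calF$ be the constant subsheaf with value $H^0(Y,\calF)$. The quotient $\calF/\calF_0$ vanishes on $Y_{\leq r_0}$ and is locally constant on each $Y_s$. It is therefore an iterated extension of sheaves $j_{s!}\calL_s$, with $\calL_s$ a local system and $s \geq r_0+1$. So it lies in $\pD^{\geq n-r+r_0+1}$, while $\calF_0 \in \pD^{\geq n}$.
\end{proof}

For coverings, this yields the \'etale form of Theorem \ref{thm:link}.

\begin{corollary}
\label{cor:etale}
Let $f:X \to Y$ be a connected covering with at most $d$ sheets, where $d \geq 2$, and let $x \in X$ be the closed point.
\begin{enumerate}
\item One has $\Lambda_X \in \pD^{\geq n-d+2}$. In particular, $H^i_x(\Lambda) = 0$ for $i \leq n-d+1$.
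\item If $n > d$, then $X - \{x\}$ is simply connected.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Theorem \ref{thm:depth} to $f_*\Lambda$, for which $r \leq d$ and $r_0 = 1$.

For (2), note that $X - \{x\}$ is connected as $n \geq 2$. Let $X' \to X - \{x\}$ be a connected finite \'etale cover of degree $\nu > 1$. Let $\calF$ be the direct image of $\Lambda_{X'}$ on $Y$; it is reflexive by Example \ref{ex:reflexive}, and has rank $1$ at $\fram$. Let $T \subset Y$ be the closed set over which the geometric fibres of $f$ are single points. The locus where $\calF$ has rank $\nu$ is $T - \{\fram\}$, so this scheme is affine by Theorem \ref{thm:affine}. But $\dim(T) \geq n-d+1 \geq 2$ by Corollary \ref{cor:codim}, a contradiction.
\end{proof}

Multiplicity enters through a standard construction.

\begin{lemma}
\label{lem:project}
Let $X$ be an $S_2$ variety with dimension $n$ and multiplicity $e$ at a closed point $x$. After replacing $(X,x)$ with an \'etale neighbourhood, there is a covering $f:X \to Y$ of a smooth connected $n$-dimensional variety, with at most $e$ sheets, such that $f^{-1}(f(x)) = \{x\}$.
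\end{lemma}
\begin{proof}
As $X$ is $S_2$, we may assume it has pure dimension $n$ \cite{Har}. Generators of a minimal reduction of $\fram_x$ define, near $x$, a map to $\A^n$ that is quasi-finite at $x$. After base change to a suitable connected \'etale neighbourhood $Y$ of the origin, some open neighbourhood of $x$ is finite over $Y$ and has $x$ as the only point in its fibre \cite[Tag 02LK]{Stacks}. The degree of this map is the multiplicity of the reduction, which is $e$.
\end{proof}

\begin{corollary}
\label{cor:lefschetz}
Let $X$ be an $S_2$ projective variety of pure dimension $n$, and let $H \subset X$ be an effective ample divisor. Let $e \geq 2$ bound the multiplicities of the points of $X - H$, and let $\ell$ be invertible on $X$. Then $H^i(X,\Lambda) \to H^i(H,\Lambda)$ is bijective for $i \leq n-e$, and injective for $i = n-e+1$.
\end{corollary}
\begin{proof}
Lemma \ref{lem:project} and Corollary \ref{cor:etale} give $\Lambda_{X-H} \in \pD^{\geq n-e+2}$. Since $X - H$ is affine, Artin vanishing \cite[\S 4.1]{BBD} shows that $H^i_c(X-H,\Lambda) = 0$ for $i \leq n-e+1$.
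\end{proof}

\subsection{Links}
\label{ss:links}

By Lemma \ref{lem:project}, Theorem \ref{thm:link} is a consequence of the following statement.

\begin{theorem}
\label{thm:linkcover}
Let $Y$ be a smooth connected complex variety of dimension $n$, and let $f:X \to Y$ be a covering with at most $d$ sheets, where $d \geq 2$. If $f^{-1}(y) = \{x\}$ for a closed point $y$, then the link $L$ of $X$ at $x$ is $(n-d)$-connected.
\end{theorem}

Finite coefficients do not detect the topological fundamental group, so we treat it separately. The argument is a local form of the one that Fulton and Lazarsfeld use for $\P^n$ in \cite[\S 6]{FL}.

We use {\em weakly constructible} complexes of $\Q$-sheaves in the classical topology, i.e., those whose cohomology sheaves are locally constant, possibly of infinite rank, along the strata of a complex analytic stratification. Such a complex $K$ lies in $\pD^{\geq c}$ if $i_S^!K$ is concentrated in degrees $\geq c - \dim(S)$ for each stratum $S$ of an adapted Whitney stratification. If $u$ is the inclusion of the complement of the zero locus of a holomorphic function, then $u_!$ preserves $\pD^{\geq c}$ \cite[\S 10.3]{KS}. Applying this repeatedly to the map $u_!u^*K \to K$ gives:
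\begin{equation}
\label{eq:cut}
\text{if $K \in \pD^{\geq c}$ and $V$ is the zero locus of $a$ holomorphic functions, then $K|_V \in \pD^{\geq c-a}$.}
\end{equation}

\begin{lemma}
\label{lem:pi1}
In the situation of Theorem \ref{thm:linkcover}, if $n > d$, then $L$ is simply connected.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:codim}, the set $Y_{\leq 1}$ has an irreducible component through $y$ of dimension $m \geq n-d+1 \geq 2$. Let $T$ be its normalisation, and pick $t \in T$ over $y$. The projection $X \times_Y T \to T$ is finite and bijective. So $X \times_Y T \subset X \times T$ is the graph of a continuous map $\sigma:T \to X$ with finite fibres.

Choose small conic neighbourhoods $X_1$ of $x$ and $T_1$ of $t$ with $\sigma(T_1 - \{t\}) \subset X_1 - \{x\}$. Set
\[ W = X_1 \times T_1, \qquad W^\circ = (X_1 - \{x\}) \times (T_1 - \{t\}), \qquad w = (x,t). \]
Both factors of $W^\circ$ are connected, since $X$ and $T$ are $S_2$ of dimension $\geq 2$. Let $V \subset W$ be the graph of $\sigma$. Local coordinates on $Y$ exhibit $V$ as the zero locus of $n$ functions, and $V - \{w\} \subset W^\circ$. Set
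\[ \Gamma = \pi_1(W^\circ) = \pi_1(L) \times \pi_1(T_1 - \{t\}), \]
and let $\Gamma' \subset \Gamma$ be the image of $\pi_1(V - \{w\})$. Then $\Gamma'$ is the graph of $\sigma_*$, so it meets $\pi_1(L) \times 1$ trivially. It is thus enough to show that $\Gamma' = \Gamma$. Let $\calL$ be the local system on $W^\circ$ attached to the representation $M = \Q[\Gamma/\Gamma']$.

Choose Whitney stratifications of $X$ and $T$ having $\{x\}$ and $\{t\}$ as strata. As $T$ is normal, we may arrange that it has no strata of codimension $1$. Let $j:W^\flat \to W$ be the inclusion of the union of the product strata of codimension $\leq 1$. Then $W^\flat \subset W^\circ$, and $K = \R j_*(\calL|_{W^\flat})$ is weakly constructible.

We have $i_S^!K = 0$ for the strata $S$ outside $W^\flat$. For a stratum $S$ of codimension $1$, the complex $i_S^!K$ lies in degrees $\geq 1$, as a local system has no sections supported on a nowhere dense set. Hence $K \in \pD^{\geq n+m}$, and $K|_V \in \pD^{\geq m}$ by \eqref{eq:cut}. In particular, the cohomology of $K|_V$ with supports in $w$ vanishes in degrees $0$ and $1$. As $K$ lies in degrees $\geq 0$, this says that
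\begin{equation}
\label{eq:restrict}
\calH^0(K)_w \to \mathop{\mathrm{colim}}_{N \ni w} H^0\big(N \cap V - \{w\},\calH^0(K)\big)
\end{equation}
is bijective, where $N$ runs over the neighbourhoods of $w$.

Since $W$ is $S_2$, removing an analytic subset of codimension $\geq 2$ does not disconnect any connected open subset. So $\calH^0(K)$ restricts to $\calL$ on $W^\circ$, and its stalk at $w$ is $M^\Gamma$. Thus \eqref{eq:restrict} is the inclusion $M^\Gamma \subset M^{\Gamma'}$. The trivial coset lies in $M^{\Gamma'}$, so it is fixed by $\Gamma$, and $\Gamma' = \Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linkcover}]
We may assume $n \geq d$. Corollary \ref{cor:etale} and the comparison of \'etale and singular cohomology give
\[ \widetilde{H}^i(L,\F_\ell) = H^{i+1}_x(\F_\ell) = 0 \quad \text{for } i \leq n-d \text{ and every prime } \ell. \]
As $L$ is a compact polyhedron, its homology is finitely generated, so $\widetilde{H}_i(L,\Z) = 0$ for $i \leq n-d$. This settles the case $n = d$. For $n > d$, we conclude by Lemma \ref{lem:pi1} and the Hurewicz theorem.
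\end{proof}

Here is an application to local Picard groups.

\begin{corollary}
\label{cor:parafactorial}
Let $X$ be a normal complex variety of dimension $n$, and let $x$ be a closed point of multiplicity $e \geq 2$. If $n \geq e+2$ and $\depth(\calO_{X,x}) \geq 3$, then every line bundle on the punctured spectrum of $\calO_{X,x}$ is trivial.
\end{corollary}
\begin{proof}
Such a line bundle extends to a reflexive coherent sheaf $M$ near $x$ that is invertible away from $x$. Let $N$ be a small conic Stein neighbourhood of $x$. Then $H^1(N - \{x\},\calO) = 0$ by the depth assumption, and $H^2(N - \{x\},\Z) = 0$ by Theorem \ref{thm:link}. By the exponential sequence, $M$ is analytically trivial on $N - \{x\}$. Being reflexive, it is free at $x$.
\end{proof}

\subsection{Cohomological dimension}
\label{ss:cd}

We use the following bookkeeping device.

\begin{notation}
For a locally closed subset $E = V(I) - V(J)$ of a noetherian affine scheme $W$, set
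\[ \calK_E = \R\Gamma_E(W,\calO_W) = \R\Gamma_I(\calO_W) \otimes^L \R\Gamma(W - V(J),\calO_W), \]
and let $\cd(E)$ be the largest $i$ with $H^i(\calK_E) \neq 0$.
\end{notation}

\begin{lemma}
\label{lem:cd}
This invariant has the following properties:
\begin{enumerate}
\item If $E' \subset E$ is closed, there is an exact triangle $\calK_{E'} \to \calK_E \to \calK_{E-E'}$. It splits if $E'$ is also open.
\item $\cd(E \cap E') \leq \cd(E) + \cd(E')$.
\item For a map $\pi:W' \to W$ of noetherian affine schemes, $\cd(\pi^{-1}E) \leq \cd(E)$. Equality holds if $\pi$ is a finite surjection of integral schemes.
\item If $E$ is closed and $U \subset E$ is an affine open subscheme, then $\cd(U) \leq \cd(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is standard. The description by \v{C}ech complexes shows that $\calK_{E \cap E'} = \calK_E \otimes^L \calK_{E'}$, and that $\calK_E$ commutes with derived pullback. This gives (2) and the inequality in (3). For the equality, apply to the top cohomology of $\calK_E$ the theorem of Gruson \cite[Theorem 4.1]{Vas}, by which the tensor product of a non-zero module with a finite faithful module is non-zero. For (4), each $H^i(\calK_E)$ is a filtered union of modules on thickenings of $E$. The corresponding thickenings of $U$ are affine, so these modules have no higher cohomology on $W - (E-U)$.
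\end{proof}

We first prove a relative bound, which is valid in mixed characteristic as well.

\begin{theorem}
\label{thm:cdrel}
Let $R$ be an excellent regular domain, and let $X \subset \A^c_R$ be a closed subscheme. Assume that $X \to Y = \Spec(R)$ is a covering with $d$ sheets. Then $\cd(X) \leq c + \max(d-2,0)$.
\end{theorem}
\begin{proof}
We begin on $Y$. By Theorem \ref{thm:affine} and Lemma \ref{lem:cd} (4), we have $\cd(Y_s) \leq \cd(Y_{\leq s})$. Lemma \ref{lem:cd} (1) then gives $\cd(Y_{\leq s-1}) \leq \cd(Y_{\leq s}) + 1$. As $Y_{\leq d} = Y$, it follows that
\begin{equation}
\label{eq:cdstrata}
\cd(Y_s) \leq d-s.
\end{equation}

Let $Y'$ be the normalisation of $Y$ in a finite normal extension of its function field containing the function fields of all the components of $X$. The $d$ points of the geometric generic fibre of $X$ extend to $Y$-maps $\sigma_1,\dots,\sigma_d:Y' \to X$, which are jointly surjective. The group $\mathrm{Aut}(Y'/Y)$ permutes these maps, and acts transitively on the geometric fibres of $Y' \to Y$. So $X' = X \times_Y Y'$ is, as a set, the union of their graphs $\Sigma_1,\dots,\Sigma_d \subset \A^c_{Y'}$. Each $\Sigma_i$ is defined by $c$ equations, so $\cd(\Sigma_i) \leq c$. By Lemma \ref{lem:cd} (3), it is enough to bound $\cd(X')$.

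Let $\pi:\A^c_{Y'} \to Y$ be the projection, and filter $X'$ by the closed sets
\[ F_s = \Sigma_1 \cup \big(X' \cap \pi^{-1}(Y_{\leq s})\big), \qquad 1 \leq s \leq d. \]
Then $F_1 = \Sigma_1$ and $F_d = X'$. At a geometric point of $Y' \times_Y Y_s$, the $\sigma_i$ take exactly $s$ distinct values, and so determine a partition of $\{1,\dots,d\}$ into $s$ blocks. The locus where a given partition occurs is defined by the equalities within its blocks. These finitely many loci are therefore closed, and hence also open.

Consequently, $F_s - F_{s-1}$ is a finite disjoint union of open and closed pieces, each of which is open and closed in some $\Sigma_i \cap \pi^{-1}(Y_s)$. By Lemma \ref{lem:cd} and \eqref{eq:cdstrata}, we get $\cd(F_s - F_{s-1}) \leq c+d-s \leq c+d-2$ for $s \geq 2$. The theorem now follows from Lemma \ref{lem:cd} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cd}]
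Let $\fran$ be the maximal ideal of $Q$. The map from $Q$ to the completion of $Q[t]_{\fran Q[t]}$ is faithfully flat with Cohen--Macaulay fibres, and its closed fibre is a field. It preserves the hypotheses, so we may assume that $Q$ is complete with an infinite coefficient field $k$.

Set $c = \hgt(I)$. After a general linear change of variables, $Q = k[[y_1,\dots,y_n,z_1,\dots,z_c]]$, where the $y_i$ generate a minimal reduction of the maximal ideal of $Q/I$. Then $Q/I$ is finite of rank $e$ over $R = k[[y_1,\dots,y_n]]$. It is equidimensional \cite{Har}, so it defines a covering with at most $e$ sheets. By Nakayama's lemma, $R[z_1,\dots,z_c] \to Q/I$ is surjective, say with kernel $I_0$. Completing shows that $I = I_0Q$. As $Q$ is flat over $R[z_1,\dots,z_c]$, Theorem \ref{thm:cdrel} gives the claim.
\end{proof}

In characteristic $p$, these bounds can be restated using the following theorem of Lyubeznik \cite[Theorem 1.1]{Lyu06}.

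\begin{theorem}
\label{thm:lyubeznik}
Let $(Q,\fran)$ be a regular local ring of characteristic $p > 0$, and let $I \subset \fran$ be an ideal. Then $H^{\dim(Q)-i}_I(Q) = 0$ if and only if some power of Frobenius kills $H^i_\fran(Q/I)$.
\end{theorem}

Together with Theorem \ref{thm:cd}, it immediately gives:

\begin{corollary}
In Theorem \ref{thm:cd}, assume $Q$ has characteristic $p > 0$, and set $n = \dim(Q/I)$. Then Frobenius is nilpotent on $H^i_\fran(Q/I)$ for $i \leq n-e+1$. In particular, if $Q/I$ is $F$-injective, then $\depth(Q/I) \geq n-e+2$.
\end{corollary}

\subsection{Examples}
\label{ss:examples}

We first show that Theorem \ref{thm:link} cannot be improved for any multiplicity and any larger dimension. The idea is to pull back a determinantal cone along a map with a topologically non-trivial fibre.

\begin{example}
\label{ex:sharp}
Fix $2 \leq d \leq n$, and set $m = n-d$. Let $C_0$ be the variety of complex $2 \times d$ matrices of rank $\leq 1$. It is the cone over $\P^1 \times \P^{d-1}$, and is Cohen--Macaulay of dimension $d+1$. A general linear projection $C_0 \to \A^{d+1}$ is finite and flat of degree $d$. Let $\phi:\A^{n+1} \to \A^{d+1}$ be given by general forms of degree $n+1$, and set
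\[ C = C_0 \times_{\A^{d+1}} \A^{n+1}, \qquad F = \phi^{-1}(0). \]
Write $\psi:C \to C_0$ for the projection, and identify $\psi^{-1}(0)$ with $F$ as a space. Then $C \to \A^{n+1}$ is finite and flat of degree $d$, so $C$ is Cohen--Macaulay. By Bertini, $C$ is smooth outside $F$, which has codimension $d+1$. Hence $C$ is normal.

The link of $C_0$ is simply connected with second Betti number $1$. Thus $H^i_{\{0\}}(C_0,\Q)$ vanishes for $i \leq 2$, and is non-zero for $i = 3$. A non-zero class gives a map $\Q_{\{0\}}[-3] \to \Q_{C_0}$ whose cone $K$ lies in $\pD^{\geq 3}$. As $C$ is defined by $d+1$ equations in $C_0 \times \A^{n+1}$, we have $\psi^*K \in \pD^{\geq m+3}$ by \eqref{eq:cut}. The triangle $\Q_F[-3] \to \Q_C \to \psi^*K$ then gives an injection
\[ H^m_{\{0\}}(F,\Q) \hookrightarrow H^{m+3}_{\{0\}}(C,\Q). \]
The source is non-zero. Indeed, $F$ is a point if $m = 0$. Otherwise, it is the cone over a smooth complete intersection of dimension $m-1$ with non-zero primitive middle cohomology.

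So the link of $C$ at its vertex has non-zero cohomology in degree $m+2 = \dim(C) - d + 1$. The vertex has multiplicity at most $d$, and hence exactly $d$ by Theorem \ref{thm:link}.
\end{example}

The cone $C_0$ also shows that Theorem \ref{thm:cd} is sharp.

\begin{example}
The ideal of $2 \times 2$ minors of a generic $2 \times e$ matrix has height $e-1$, and the quotient has multiplicity $e$ at the origin. In characteristic $0$, its cohomological dimension is $2e-3 = (e-1) + e - 2$ by \cite{BS}.
\end{example}

Some hypothesis such as $S_2$ is unavoidable.

\begin{example}
The union of two transverse $n$-planes in $\C^{2n}$ has multiplicity $2$ and a disconnected link, for every $n$. Similarly, gluing together the two points of one unramified fibre of a smooth connected double covering of $\P^n$ gives an irreducible variety, finite of degree $2$ over $\P^n$, with $H^1 \neq 0$.
\end{example}

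\section{A projective analogue}

We now deduce Theorem \ref{thm:barth} by applying the local theory at the vertex of a cone. The following notation is in force for the rest of the paper.

\begin{notation}
Let $f:X \to \P^n$ be as in Theorem \ref{thm:barth}. Then $n \geq 1$, and $X$ has pure dimension $n$ by \cite{Har}. Set
\[ \calO_X(1) = f^*\calO(1), \qquad A = \bigoplus_{j \geq 0} H^0(X,\calO_X(j)), \qquad C = \Spec(A). \]
Let $v \in C$ be the vertex, and set $P = C - \{v\}$. Thus $P \to X$ is the pullback of the $\mathbf{G}_m$-torsor $\A^{n+1} - \{0\} \to \P^n$.
\end{notation}

\begin{lemma}
\label{lem:cone}
The map $C \to \A^{n+1}$ is a covering with at most $d$ sheets, and $v$ is the only point over the origin.
\end{lemma}
\begin{proof}
The map is finite of degree $d$, the variety $C$ has pure dimension $n+1$, and $A_0 = k$. So only the condition $S_2$ needs checking. It holds on $P$, which is smooth over $X$. Since $X$ is reduced of pure positive dimension, $H^0(X,\calO_X(j)) = 0$ for $j < 0$. Hence $A = \Gamma(P,\calO_P)$, and $A$ has depth $\geq 2$ at $v$.
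\end{proof}

Coefficients prime to the characteristic are handled by the Gysin sequence.

\begin{lemma}
\label{lem:ell}
Theorem \ref{thm:barth} (1) holds when $N = \ell$ is a prime invertible in $k$.
\end{lemma}
\begin{proof}
The cone $C$ is acyclic, since the grading contracts it to $v$. So Corollary \ref{cor:etale} shows that the reduced cohomology of $P$ with coefficients in $\Lambda = \F_\ell$ vanishes in degrees $\leq n+1-d$. Set $h = c_1(\calO_X(1))$, and consider the exact sequence
\[ H^{i-1}(P,\Lambda) \to H^{i-2}(X,\Lambda) \xrightarrow{\ h\ } H^i(X,\Lambda) \to H^i(P,\Lambda). \]
Multiplication by $h$ is surjective for $1 \leq i \leq n+1-d$, and injective for $2 \leq i \leq n+2-d$. As $X$ is connected, the powers of $h$ span the cohomology in degrees $\leq n+1-d$, and are non-zero in degrees $\leq n+2-d$.
\end{proof}

At the characteristic, we use the coherent bound instead.

\begin{lemma}
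\label{lem:p}
If $k$ has characteristic $p > 0$ and $1 \leq i \leq n+1-d$, then Frobenius is nilpotent on $H^i(X,\calO_X)$, and $H^i(X,\F_p) = 0$.
\end{lemma}
\begin{proof}
Choose a closed embedding $C \subset \A^{n+1} \times \A^c$ over $\A^{n+1}$. Theorem \ref{thm:cdrel} gives $\cd(C) \leq c+d-2$. By Theorem \ref{thm:lyubeznik}, Frobenius is nilpotent on the local cohomology of $A$ at $v$ in degrees $\leq n+2-d$. For $i \geq 1$, the group $H^i(X,\calO_X)$ is the degree $0$ part of the $(i+1)$-st local cohomology module, compatibly with Frobenius. This proves the first claim.

The second follows from the Artin--Schreier sequence. Indeed, Frobenius minus the identity is injective on $H^i(X,\calO_X)$ by the first claim. It is surjective on $H^{i-1}(X,\calO_X)$, as this space is finite dimensional and $k$ is algebraically closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barth}]
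Assertion (1) says that the cone of $\R\Gamma(\P^n,\Z/N) \to \R\Gamma(X,\Z/N)$ has no cohomology in degrees $\leq n+1-d$. By d\'evissage, we may assume $N$ is prime. Lemmas \ref{lem:ell} and \ref{lem:p} then apply, the latter because $\P^n$ has no higher $\F_p$-cohomology in characteristic $p$.

For (2), the space $P$ is homotopy equivalent to the link of $C$ at $v$. It is therefore $(n+1-d)$-connected by Lemma \ref{lem:cone} and Theorem \ref{thm:linkcover}. Since $\C^{n+1} - \{0\}$ is $2n$-connected, the map $P \to \C^{n+1} - \{0\}$ is $(n+2-d)$-connected. It is the pullback of $f$ along a fibre bundle, so the two maps have the same homotopy fibres. Hence $f$ is $(n+2-d)$-connected, as claimed.
\end{proof}

In particular, a normal covering of small degree carries no new line bundles.

\begin{corollary}
If $k = \C$, $X$ is normal, and $d \leq n-1$, then $\Pic(X) = \Z \cdot \calO_X(1)$.
\end{corollary}
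\begin{proof}
Theorem \ref{thm:barth} (2) shows that $H^1(X,\Z) = 0$, and that $H^2(X,\Z)$ is freely generated by $c_1(\calO_X(1))$. So $\Pic^0(X)$ is the vector group $H^1(X,\calO_X)$. It is also compact, as $X$ is normal, and hence it is zero.
\end{proof}

Finally, the range in Theorem \ref{thm:barth} is optimal for all $2 \leq d \leq n$.

\begin{example}
Let $C$ be the cone of Example \ref{ex:sharp}, and set $X = (C - \{0\})/\C^*$. This is a connected normal covering of $\P^n$ of degree $d$. Set $i = n+2-d$, so that $H^i(C - \{0\},\Q) \neq 0$. By Theorem \ref{thm:barth}, the group $H^{i-1}(X,\Q)$ comes from $\P^n$, so multiplication by $c_1(\calO_X(1))$ is injective on it. The Gysin sequence then shows that $H^i(X,\Q)$ surjects onto $H^i(C - \{0\},\Q)$. This surjection kills the image of $H^i(\P^n,\Q)$, so $H^i(\P^n,\Q) \to H^i(X,\Q)$ is not surjective.
\end{example}

\end{document}
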